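\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\title{Complete Intersections with Smooth Dual in Prime Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Kleiman and Piene on hypersurfaces with smooth dual variety. A smooth hypersurface of degree $d\geq 3$ and dimension at least two has smooth dual if and only if $d-1$ is a power of the characteristic and the hypersurface is projectively equivalent to the Fermat hypersurface. We characterize these hypersurfaces as extremal for the degree of the dual, and we list all smooth complete intersections with smooth dual. Along the way we prove that a general tangent hyperplane to any smooth complete intersection is tangent at exactly one point. In particular, the Gauss map is generically injective.
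\end{abstract}

\maketitle

\section{Introduction}

The tangent hyperplanes to a smooth hypersurface $X\subset\PP^n$ form another hypersurface $X^*$, the dual of $X$. Over the complex numbers, $X^*$ is singular as soon as $X$ has degree three or more. Prime characteristic is different, as has been understood since the work of Wallace \cite{Wal56}. If $q$ is a power of the characteristic, then the dual of the Fermat hypersurface of degree $q+1$ is again a Fermat hypersurface.

In this paper, we show that this example is essentially the only one. This was conjectured by Kleiman and Piene in 1991 \cite[Conjecture 2]{KP91}; we follow the formulation in \cite[\S 8]{KKP22}. The case of curves is due to Homma \cite{Hom87} and Hefez \cite{Hef89}, the case of surfaces to Kleiman and Piene \cite[Theorem 14]{KP91}, and the case of hypersurfaces of general type to Noma \cite{Nom95}. (See the introduction of \cite{Che22} for a survey.) These results leave open the Fano and Calabi--Yau hypersurfaces of dimension at least three, and hence, in any fixed degree, all but finitely many dimensions.

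To state our results, fix an algebraically closed field of characteristic $p>0$. Let $X\subset \PP^n$ be a smooth hypersurface of degree $d\geq3$, where $n\geq2$. We show in Theorem \ref{main} that $\deg X^*\geq d$, and that the following are equivalent:
\begin{enumerate}
\item $X^*$ is smooth.
\item $\deg X^*=d$.
\item Either $X$ is projectively equivalent to the hypersurface $x_0^{q+1}+\dots+x_n^{q+1}=0$, where $q$ is a power of $p$, or $X$ is a plane cubic and $p=2$.
\end{enumerate}
Apart from quadric hypersurfaces, no other smooth complete intersection has a smooth dual (Corollary \ref{list}). On the other hand, Example \ref{injective} shows that injectivity of the Gauss map does not single out the Fermat hypersurface.

To obtain this classification, we need to know at how many points a general tangent hyperplane is tangent. Theorem \ref{contact} says that, for {\it every} smooth complete intersection, the answer is one. It follows that the Gauss map of a smooth complete intersection is generically injective, which is the subject of a second conjecture of Kleiman and Piene. Generic injectivity had been established in low dimension \cite{Kaj89, KP91} and, by Noma, for complete intersections of general type of dimension at least three \cite{Nom97}. Our theorem has no hypothesis on the dimension or on the canonical class. In higher codimension it concerns the conormal map, and so it asserts more than the statement about the Gauss map.

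Our starting point is the treatment of non-Frobenius split cubic surfaces of characteristic two by Kadyrsizova, Kenkel, Page, Singh, Smith, Vraciu and Witt \cite{KKP21}. They encode such a cubic by a matrix, so that its gradient is a Frobenius map followed by a linear map, and they recognize these cubics by the degeneracy of their hyperplane sections. The matrix description was extended to all degrees $q+1$ in \cite{KKP22}; it also appears in \cite{Bea90}. We apply this idea to {\it tangent} hyperplane sections. When $X^*$ is smooth, these sections are so singular that the gradient carries every tangent hyperplane onto a hyperplane. That forces the equation of $X$ to be given by a matrix; see Section \ref{linalg}.

The proof of Theorem \ref{contact} rests on the fact that a second point of tangency produces a relation of low degree. This observation also underlies \cite{Kaj89} and \cite{Nom97}, where it is played against the positivity of the canonical class. We instead restrict to a plane of hyperplanes, where it gives an inequality between two polar degrees. The inequality leaves only cubic hypersurfaces and intersections of quadrics, which need their own arguments.

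Throughout, $k$ is an algebraically closed field of characteristic $p>0$.

\section{Definitions and Preliminary Material}\label{prelim}

Let $V$ be a vector space of dimension $n+1$. We write $\PP^n=\PP(V)$ for the space of lines in $V$, so that $\PP(V^*)$ is the space of hyperplanes, and we use the same convention for projective bundles. When scaling is immaterial, one letter denotes both a point and a vector representing it. The gradient of a form $f$ at $v\in V$ is an element $\nabla f(v)\in V^*$. For intersection theory we refer to \cite{Ful98}.

By a {\bf smooth complete intersection} we mean a smooth variety $X\subset\PP^n$ of dimension $N=n-c\geq1$ cut out by $c\geq1$ forms $f_1,\dots,f_c$ of degrees $e_i+1\geq2$. Its {\bf conormal variety} is
$$
C=\{(v,H)\in X\times\PP(V^*) \,:\, H \text{ contains the embedded tangent space to } X \text{ at } v\}.
$$
The gradients of the $f_i$ make $E=\bigoplus_i\OO_X(-e_i)$ a subbundle of $V^*\otimes\OO_X$, and $C=\PP(E)$. So $C$ is smooth and irreducible of dimension $n-1$.

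The {\bf conormal map} is the projection $\pi\colon C\to\PP(V^*)$. It is finite, because $\pi^*\OO(1)=\OO_{\PP(E)}(1)$ and $E^\vee$ is ample. Its image, with the reduced structure, is therefore an irreducible hypersurface $X^*$, the {\bf dual variety}. The map $C\to X^*$ is purely inseparable if and only if its general fiber is a single point. The {\bf Gauss map} sends a point of $X$ to its embedded tangent space. For a hypersurface, $C=X$ and the two maps coincide.

Let $h$ and $\eta$ be the pullbacks to $C$ of the hyperplane classes of $\PP(V)$ and $\PP(V^*)$. Write $s_j$ for the complete symmetric polynomial of degree $j$. Since the total Segre class of $E$ is $\prod_i(1-e_ih)^{-1}$, the first two {\bf polar degrees} of $X$ are
\begin{equation}\label{polar}
\delta_0=\int_C\eta^{n-1}=s_N(e_1,\dots,e_c)\deg X,\qquad
\delta_1=\int_Ch\,\eta^{n-2}=s_{N-1}(e_1,\dots,e_c)\deg X.
\end{equation}
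Note that $\delta_0=\deg\pi\cdot\deg X^*$.

We will need the existence of graded big Cohen--Macaulay algebras, in the following form.

\begin{theorem}\label{HH} \cite[5.15]{HH92}
Let $S$ be an $\mathbb N$-graded domain, finitely generated over $S_0=k$. There is an $\mathbb N$-graded domain $S^+$, containing $S$ as a graded subring and integral over $S$, on which every homogeneous system of parameters of $S$ is a regular sequence.
\end{theorem}

For plane curves only, we also use a special case of a theorem of Max Noether, valid in all characteristics.

\begin{theorem}\label{noether} \cite[2.1]{Har86}
On a smooth plane curve of degree $d\geq4$, the only line bundle of degree $d$ with three linearly independent sections is $\OO(1)$.
\end{theorem}

\section{Frobenius Forms and the Linear Algebra of their Gradients}\label{linalg}

Let $q=p^e$ with $e\geq1$, and let $\vec x$ be the column of variables $x_0,\dots,x_n$. For a matrix $B$, write $B^{[q]}$ for the matrix of $q$-th powers of its entries. Following \cite{KKP21, KKP22}, a {\bf Frobenius form} is a form
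$$
f=(\vec x^{\,[q]})^{tr}A\,\vec x,
$$
where $A$ is a square matrix of scalars. Equivalently, $f$ is a form of degree $q+1$ in the ideal $\langle x_0^q,\dots,x_n^q\rangle$. Its gradient is
\begin{equation}\label{gradient}
\nabla f=A^{tr}\vec x^{\,[q]},
\end{equation}
so $f$ defines a smooth hypersurface exactly when $A$ is invertible. In that case, a linear change of coordinates brings $f$ to $x_0^{q+1}+\dots+x_n^{q+1}$; see \cite{Bea90} or \cite[6.1]{KKP22}.

The dual can be read off from the matrix. This is known \cite[8.6]{KKP22}, but the proof is short.

\begin{proposition}\label{dualmatrix}
If $X$ is defined by the Frobenius form with invertible matrix $A$, then $X^*$ is defined by the Frobenius form with matrix $(A^{tr})^{-1}$. In particular, $X^*$ is smooth.
\end{proposition}

\begin{proof}
Put $\vec y=A^{tr}\vec x^{\,[q]}$. Then $f=\vec y^{\;tr}\vec x$, so
$$f^q=(\vec y^{\,[q]})^{tr}\vec x^{\,[q]}=(\vec y^{\,[q]})^{tr}(A^{tr})^{-1}\vec y.$$
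Thus $X^*$ lies in the stated hypersurface, which is smooth and hence irreducible.
\end{proof}

\subsection{Recognizing a Frobenius Map}
The map \eqref{gradient} takes every hyperplane to a hyperplane. Conversely, it is enough to know this for a nonlinear hypersurface of hyperplanes. The next statement is a variant of the fundamental theorem of projective geometry.

\begin{proposition}\label{recognize}
Let $n\geq3$, and let $\varphi\colon\PP^n\to\PP^n$ be given by forms $g_0,\dots,g_n$ of degree $q\geq1$ with no common zero. Let $Y\subset\PP(V^*)$ be an irreducible hypersurface of degree at least two. Suppose that $\varphi(H)$ lies in a hyperplane for general $H\in Y$. Then each $g_i$ is the $q$-th power of a linear form.
\end{proposition}

\begin{proof}
The morphism $\varphi$ is finite. Let $\Gamma$ be the closed set of pairs of hyperplanes $(H,M)$ with $H\in Y$ and $\varphi(H)\subset M$. For such a pair, $\varphi(H)=M$ and $H$ is a component of $\varphi^{-1}(M)$. So $\Gamma$ maps bijectively onto $Y$, and its second projection has finite fibers. Hence $\Gamma$ is irreducible, and the hyperplanes $M$ that occur form a hypersurface.

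We first show that $\varphi$ takes lines onto lines. Choose $n-1$ general points $(H_i,M_i)$ of $\Gamma$. The $H_i$ are linearly independent, and so are the $M_i$. Therefore $\varphi$ maps the line $\bigcap H_i$ into the line $\bigcap M_i$.

A general line of $\PP^n$ arises in this way. Indeed, the hyperplanes containing it form a general $\PP^{n-2}$ in $\PP(V^*)$, with $n-2\geq1$. This space meets $Y$ in a reduced hypersurface of degree at least two, so it is spanned by $n-1$ points of $Y$. Thus the rational map from the irreducible variety $\Gamma^{n-1}$ to the Grassmannian of lines is dominant.

The condition that the restrictions of the $g_i$ to a line span a space of dimension at most two is closed. So every line is mapped into a line, and by finiteness onto it.

Next, $\varphi$ is injective. Suppose that $\varphi(a)=\varphi(b)$ with $a\neq b$, and take a line $\ell$ through $a$ missing $b$. For general $t\in\ell$, the line joining $b$ to $t$ maps onto the line through $\varphi(a)$ and $\varphi(t)$, which is $\varphi(\ell)$. So the plane spanned by $b$ and $\ell$ maps into $\varphi(\ell)$, contradicting finiteness.

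It follows that the preimage of a hyperplane contains the line through any two of its points. The zero set of each $g_i$ is therefore a hyperplane, and $g_i$ is a power of a linear form.
\end{proof}

\section{Points of Tangency of a General Tangent Hyperplane}

In this section we prove the following.

\begin{theorem}\label{contact}
Let $X\subset\PP^n$ be a smooth complete intersection. Then the conormal map $C\to X^*$ is purely inseparable. That is, a general tangent hyperplane is tangent to $X$ at exactly one point. In particular, the Gauss map of $X$ is generically injective.
\end{theorem}

The last sentence follows from the others: if two points have the same embedded tangent space, then every hyperplane tangent at one is tangent at the other.

For the rest of the section, {\it we assume that $C\to X^*$ is not purely inseparable}, and we work toward a contradiction. The fiber product $C\times_{X^*}C$ then has an irreducible component $Z$, other than the diagonal, that dominates $X^*$. Give $Z$ its reduced structure. It is projective of dimension $n-1$, and the two projections $p_1,p_2\colon Z\to C$ are finite and surjective. Write
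$$
p_i=(u_i,y),\qquad u_i\colon Z\to X,\qquad y\colon Z\to X^*.
$$
The hyperplane $y(z)$ is tangent to $X$ at both $u_1(z)$ and $u_2(z)$. These two points are distinct for $z$ in a dense open set $Z^\circ$.

For a morphism $u$ to a projective space and a curve $D$ in its source, $\deg_Du$ denotes the degree of $u^*\OO(1)$ on $D$.

\subsection{An Inequality between Polar Degrees}
In a plane, two distinct lines through a point determine that point. This has a numerical consequence.

\begin{proposition}\label{inequality}
We have $\delta_0\leq2\delta_1$. Consequently, $X$ is a cubic hypersurface or an intersection of quadrics.
\end{proposition}

\begin{proof}
Let $G$ be the Grassmannian of three-dimensional subspaces $U\subset V^*$, and let
$$I=\{(z,U)\in Z\times G: y(z)\in \PP(U)\}.$$
This is an irreducible variety of dimension $(n-1)+2(n-2)=\dim G+1$.

Regard $u_1(z)$ and $u_2(z)$ as linear functionals on $V^*$; both vanish on $y(z)$. Let $I'\subset I$ be the closed subset where their restrictions to $U$ are linearly dependent. For $z\in Z^\circ$, they are independent on the span of $y(z)$ and two general vectors. So $I'\neq I$, and $\dim I'\leq\dim G$. Thus, for general $U$, the set $y^{-1}(\PP(U))$ has pure dimension one, and only finitely many of its points $z$ satisfy $(z,U)\in I'$.

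Let $D$ be a component of $y^{-1}(\PP(U))$. On $D$, the kernel of $U^*\otimes\OO_D\to y^*\OO(1)$ is a bundle of rank two with determinant $y^*\OO(-1)$. It receives a generically injective map from $u_1^*\OO(-1)\oplus u_2^*\OO(-1)$. Taking determinants gives
$$
\deg_Dy\leq\deg_Du_1+\deg_Du_2.
$$
The components $D$, with suitable positive multiplicities, represent the $(n-2)$-nd power of $c_1(y^*\OO(1))$. Summing, and using the projection formula, we obtain
$$
\deg p_1\cdot\delta_0=\deg p_2\cdot\delta_0\leq(\deg p_1+\deg p_2)\,\delta_1.
$$
Hence $\deg p_1=\deg p_2$ and $\delta_0\leq2\delta_1$.

For the second statement, suppose that some $e_i$, say $e_1$, is at least two. We have
$$
s_N(e_1,\dots,e_c)=e_1\,s_{N-1}(e_1,\dots,e_c)+s_N(e_2,\dots,e_c),
$$
and the last term is positive if $c\geq2$. So \eqref{polar} gives $\delta_0>2\delta_1$ unless $c=1$ and $e_1=2$.
\end{proof}

\subsection{Cubic Hypersurfaces}
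For cubics, Proposition \ref{inequality} is an equality. We use the Koszul complex to analyze this boundary case.

\begin{proposition}\label{cubic}
$X$ is not a cubic hypersurface.
\end{proposition}

\begin{proof}
Suppose that $X$ is defined by a cubic form $f$. A line cannot be tangent to a smooth plane cubic at two points, so $n\geq3$. Let $R=k[x_0,\dots,x_n]/\langle f\rangle$, let $x\in V\otimes R_1$ be the vector of coordinates, and put $g=\nabla f(x)\in V^*\otimes R_2$. Since $X$ is smooth, $R$ is finite over the subring $k[g]$ generated by the entries of $g$.

View $k(Z)$ as an extension of $k(X)$ through $u_1$. The map $u_2$ is given by a vector $w\in V\otimes k(Z)$, not proportional to $x/x_0$, such that
$$f(w)=0\quad\text{and}\quad\nabla f(w)=t\,\nabla f(x/x_0)\quad\text{for some nonzero } t\in k(Z).$$
Put $L=k(Z)(\sqrt t)$. Then $R$ is a graded subring of the polynomial ring $L[x_0]$. The vector $x'=x_0w/\sqrt t$ has entries of degree one in $L[x_0]$, and it satisfies
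$$
f(x')=0,\qquad\nabla f(x')=g,\qquad x\wedge x'\neq0.
$$
So $x\mapsto x'$ defines a ring homomorphism $R\to L[x_0]$ fixing $k[g]$. In particular, the entries of $x'$ are integral over $k[g]$. Thus $S=R[x']$ is a graded domain of dimension $n$, finite over $k[g]$, with $S_0=k$. Let $S^+$ be as in Theorem \ref{HH}. Its degree zero part is integral over $k$, and hence equals $k$.

Consider the Koszul complex $\bigwedge^\bullet V\otimes S^+$, whose differential $\iota$ is contraction with $g$. It raises the degree of coefficients by two. In a general basis of $V^*$, the first $n$ of the $n+1$ entries of $g$ form a system of parameters for $S$, and so a regular sequence on $S^+$. The complex is the mapping cone of multiplication by the last entry on the acyclic Koszul complex of the first $n$. Therefore it is exact in homological degrees two and higher.

By Euler's formula, $\iota(x)=3f(x)=0$ and $\iota(x')=3f(x')=0$. So $x\wedge x'$ is a $2$-cycle with coefficients of degree two. Hence
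$$
x\wedge x'=\iota(\theta)
$$
for some $\theta$ with coefficients of degree zero; that is, $\theta$ is a nonzero element of $\bigwedge^3V$. Now $\iota(x\wedge\theta)=-x\wedge x\wedge x'=0$. So $x\wedge\theta$ is a boundary with coefficients of degree one, which forces $x\wedge\theta=0$.

The entries of $x$ are linearly independent over $k$, so $v\wedge\theta=0$ for every $v\in V$. This is impossible for a nonzero $\theta\in\bigwedge^3V$, since $\dim V\geq4$.
\end{proof}

\subsection{Intersections of Quadrics}
We may now assume that $X$ is cut out by a $c$-dimensional vector space $W$ of quadratic forms. For $\nu\in W$, write $Q_\nu$ for the form and $B_\nu=\nabla Q_\nu\colon V\to V^*$ for its polarization. Thus
$$
Q_\nu(v+w)=Q_\nu(v)+Q_\nu(w)+\langle B_\nu v,w\rangle,
$$
and $\langle B_\nu v,w\rangle$ is symmetric in $v$ and $w$. Smoothness of $X$ says that
\begin{equation}\label{smooth}
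B_\nu v\neq0\quad\text{whenever } v\in X \text{ and } \nu\neq0.
\end{equation}
We have $C=X\times\PP(W)$ and $\pi(v,\nu)=B_\nu v$. Write $p_i=(u_i,\lambda_i)$ in these terms, so that
\begin{equation}\label{classes}
y^*\OO(1)\cong u_1^*\OO(1)\otimes\lambda_1^*\OO(1)\cong u_2^*\OO(1)\otimes\lambda_2^*\OO(1).
\end{equation}
For $z\in Z$, define a linear form on $W$, up to scalar, by
$$
\beta_z(\nu)=\langle B_\nu u_1(z),u_2(z)\rangle.
$$
It vanishes at $\lambda_1(z)$ and at $\lambda_2(z)$, because the hyperplane $y(z)$ contains both points. For $z\in Z^\circ$, we have $\beta_z=0$ if and only if the line through $u_1(z)$ and $u_2(z)$ lies on $X$. We will show that these lines do lie on $X$, and then that there are too few of them.

\begin{lemma}\label{fiber}
If $\beta_z\neq0$, then $z$ lies on an irreducible closed subvariety $F\subset Z$ on which $u_1$ and $\lambda_2$ are constant, and for which $\lambda_1\colon F\to\PP(W)$ is finite and surjective. The same holds with the indices $1$ and $2$ exchanged.
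\end{lemma}

\begin{proof}
Let $F$ be a component through $z$ of the fiber of $u_1$. It has dimension at least $(n-1)-N=c-1$, and it is finite over $\PP(W)$. So it has dimension $c-1$ and maps onto $\PP(W)$.

Take $\nu\in W$ with $\beta_z(\nu)\neq0$, and let $\Lambda$ be the two-dimensional space spanned by $\nu$ and $\lambda_1(z)$. The preimage of the line $\PP(\Lambda)$ is cut out in $F$ by $c-2$ equations. So it contains an irreducible curve $D$ through $z$, and $D$ maps onto $\PP(\Lambda)$. Since $u_1$ is constant on $D$, the restriction of $\beta$ to $\Lambda$ defines a map
$$
\lambda_1^*\OO(1)\cong(\Lambda\otimes\OO_D)/\lambda_1^*\OO(-1)\longrightarrow u_2^*\OO(1),
$$
which is nonzero at $z$. Hence $\deg_D\lambda_1\leq\deg_Du_2$. But \eqref{classes} gives $\deg_D\lambda_1=\deg_Du_2+\deg_D\lambda_2$. So $\lambda_2$ is constant on $D$.

Letting $\nu$ vary, we see that the closed subset of $F$ where $\lambda_2=\lambda_2(z)$ dominates $\PP(W)$. It is therefore all of $F$. The last statement follows by symmetry.
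\end{proof}

\begin{lemma}\label{secant}
We have $\beta_z=0$ for every $z\in Z$.
\end{lemma}

\begin{proof}
Let $K=\bigcap_\nu\ker B_\nu$. Every hyperplane in $X^*$ contains $K$, and $X^*$ is a hypersurface, so $\dim K\leq1$. Hence $W_0=\{\nu:Q_\nu|_K=0\}$ has codimension at most one in $W$. If the lemma fails, we can choose $z$ such that $\beta_z\neq0$ and such that $W_0$ and $\lambda_1(z)$ span $W$. Since $\beta_z$ vanishes at $\lambda_1(z)$, it suffices to show that $\beta_z$ vanishes on $W_0$.

Take $F$ as in Lemma \ref{fiber}, and fix vectors $v$ and $\mu$ representing the constant values of $u_1$ and $\lambda_2$. Let $M=\lambda_1^*\OO(1)|_F$, which is isomorphic to $u_2^*\OO(1)|_F$ by \eqref{classes}. The maps $\lambda_1$ and $u_2$ on $F$ are given by nowhere vanishing vectors
$$\lambda\in W\otimes H^0(F,M)\quad\text{and}\quad w\in V\otimes H^0(F,M),$$
which we can normalize so that
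\begin{equation}\label{onF}
B_\mu w=B_\lambda v.
\end{equation}

{\it Step 1: for each nonzero $\nu\in W$, there is a vector $v_\nu\in V$ with $B_\nu w=B_\lambda v_\nu$.}
Let $z'\in F$ satisfy $\beta_{z'}\neq0$. By Lemma \ref{fiber} with the indices exchanged, some point of $Z$ has the same values of $u_2$ and $\lambda_1$ as $z'$, and has $\lambda_2=\nu$. So the closed set
$$
\{(z',t)\in F\times X:\ \pi(t,\lambda_1(z'))=\pi(u_2(z'),\nu)\}
$$
has a component mapping onto $F$. On this component, the defining equation gives $t^*\OO(1)\otimes M\cong M$, so $t$ is constant. For this value of $t$, the sections $B_\lambda t$ and $B_\nu w$ of $V^*\otimes M$ vanish nowhere and are proportional at each point of $F$. Their ratio is a regular function on $F$, and hence a constant.

{\it Step 2: for $\nu\in W_0$ and $z',z''\in F$, we have $\langle B_\nu u_2(z'),u_2(z'')\rangle=0$.}
Since $\lambda_1$ is surjective on $F$, it identifies $W^*$ with a subspace of $H^0(F,M)$. By Step 1, the entries of every $B_\nu w$ lie in this subspace. Apply a linear retraction $H^0(F,M)\to W^*$ to the entries of $w$. We obtain a linear map $\tau\colon W\to V$ with $B_\nu(w-\tau(\lambda))=0$ for all $\nu$. In other words, $w\equiv\tau(\lambda)$ modulo $K$.

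For $\nu\in W_0$, the form $Q_\nu$ factors through $V/K$. So $Q_\nu(\tau(\lambda))=Q_\nu(w)=0$ on $F$, and $Q_\nu$ vanishes on the linear space $\tau(W)+K$. This space is then totally isotropic for $B_\nu$, and it contains $u_2(F)$.

{\it Step 3: the point $v$ lies in $u_2(F)$.}
Evaluate \eqref{onF} at a point of $F$ where $\lambda_1=\mu$. We get a vector $w'$, representing a point of $u_2(F)$, such that $\kappa=w'-v$ lies in $\ker B_\mu$. By \eqref{onF} and the surjectivity of $\lambda_1$, each $B_\nu v$ lies in the image of $B_\mu$. So $\langle B_\nu v,\kappa\rangle=0$ by symmetry. Therefore
$$Q_\nu(\kappa)=Q_\nu(w')-Q_\nu(v)-\langle B_\nu v,\kappa\rangle=0\quad\text{for all }\nu\in W.$$
Now \eqref{smooth} forces $\kappa=0$.

Steps 2 and 3 show that $\beta_z$ vanishes on $W_0$, as required.
\end{proof}

The next lemma limits the size of certain families of lines on $X$.

\begin{lemma}\label{chern}
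Assume $c\geq2$. Let $T$ be an irreducible projective variety, and let $\mathcal S\subset V\otimes\OO_T$ be a subbundle of rank two whose fibers give lines on $X$. Suppose that the total Chern class of $\mathcal S$ is $(1-a)(1-b)$, where $a$ is the class of a globally generated line bundle and $b$ is the class of an ample one. Then $\dim T\leq N-2$.
\end{lemma}

\begin{proof}
If not, then after passing to a subvariety we may assume that $\dim T=N-1$. Let $\rho\colon\PP(\mathcal S)\to T$ be the projection, and put $\xi=c_1(\OO_{\PP(\mathcal S)}(1))$.

The annihilator $\mathcal S^\perp\subset V^*\otimes\OO_T$ has rank $n-1$. The rule $\nu\otimes v\mapsto B_\nu v$ maps $W\otimes\OO_{\PP(\mathcal S)}(-1)$ into $\rho^*\mathcal S^\perp$, because the lines lie on $X$. By \eqref{smooth}, this map is injective on fibers. The quotient is a vector bundle of rank $n-1-c=N-1$, so its $N$-th Chern class is zero. Its total Chern class is
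$$
\frac{1}{(1+a)(1+b)(1-\xi)^c}.
$$

We have $\rho_*1=0$ and $\rho_*\xi^{j+1}=s_j(a,b)$. Thus $\rho_*$ takes a power series in $\xi$ to its divided difference at $a$ and $b$. In particular,
$$
\rho_*(1-\xi)^{-c}=\frac1{(1-a)(1-b)}\sum_{i=0}^{c-1}\frac1{(1-a)^i(1-b)^{c-1-i}}.
$$
We conclude that the part of degree $N-1$ of
$$
\frac1{(1-a^2)(1-b^2)}\sum_{i=0}^{c-1}\frac1{(1-a)^i(1-b)^{c-1-i}}
$$
has integral zero on $T$. But all coefficients of this series are nonnegative, and the coefficient of $b^{N-1}$ is positive because $c\geq2$. Every monomial of degree $N-1$ in $a$ and $b$ has nonnegative integral, and $\int_Tb^{N-1}>0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{contact}]
By Propositions \ref{inequality} and \ref{cubic}, $X$ is an intersection of quadrics. By Lemma \ref{secant}, for $z\in Z^\circ$ the line $\ell_z$ through $u_1(z)$ and $u_2(z)$ lies on $X$.

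We have $\lambda_1(z)\neq\lambda_2(z)$ for such $z$. Otherwise $B_{\lambda_1(z)}$ would take $u_1(z)$ and $u_2(z)$ to proportional vectors, and so would kill a point of $\ell_z$, contrary to \eqref{smooth}. In particular, $c\geq2$.

The set $p_2(Z^\circ)$ contains a dense open subset of $X\times\PP(W)$. So we can fix a nonzero $\mu\in W$ such that a general point of $X$ has the form $u_2(z)$, with $z\in Z^\circ$ and $\lambda_2(z)=\mu$. Let $T_\mu$ be the set of triples $(v,\bar\nu,\ell)$, where $\ell$ is a line on $X$, $v\in\ell$, $\bar\nu\in\PP(W/k\mu)$, and
$$
B_\mu(\ell)\ \text{ is the line spanned by } B_\mu v \text{ and } B_\nu v.
$$
By \eqref{smooth}, $B_\mu(\ell)$ and the indicated span are always lines. So this is a closed condition, and $T_\mu$ is projective.

The projection $T_\mu\to X\times\PP(W/k\mu)$ is finite. Indeed, once $v$ and $\bar\nu$ are fixed, $\ell\times\{\mu\}$ must be a component of the preimage of a fixed line under the finite map $\pi$. Let $a$ and $\zeta$ be the pullbacks to $T_\mu$ of the hyperplane classes of the two factors. Then $a+\zeta$ is ample.

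Let $\mathcal S$ be the tautological bundle of rank two on $T_\mu$. The map $B_\mu$ identifies $\mathcal S$ with the bundle spanned by $B_\mu v$ and $B_\nu v$. The latter has a line subbundle of class $-a$, with quotient of class $-a-\zeta$. Applying Lemma \ref{chern} to each component gives $\dim T_\mu\leq N-2$. So the lines occurring in $T_\mu$ sweep out a set of dimension at most $N-1$.

However, suppose that $z\in Z^\circ$ and $\lambda_2(z)=\mu$. Then $B_\mu u_2(z)$ is proportional to $B_{\lambda_1(z)}u_1(z)$, so the triple $(u_1(z),\overline{\lambda_1(z)},\ell_z)$ belongs to $T_\mu$. The line $\ell_z$ contains $u_2(z)$. By our choice of $\mu$, these lines cover a dense subset of $X$. This contradiction completes the proof.
\end{proof}

\section{Classification of Complete Intersections with Smooth Dual}

We state the classification first for hypersurfaces, then in general, before giving the proofs.

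\begin{theorem}\label{main}
Let $X\subset\PP^n$ be a smooth hypersurface of degree $d\geq3$, where $n\geq2$. Then $\deg X^*\geq d$, and the following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $X^*$ is smooth.
\item $\deg X^*=d$.
\item Either $X$ is defined by a Frobenius form, or $X$ is a plane cubic and $p=2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{list}
A smooth complete intersection has smooth dual if and only if it is projectively equivalent to one of the following:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item A quadric hypersurface.
\item The hypersurface $x_0^{q+1}+\dots+x_n^{q+1}=0$, where $q=p^e$ and $e\geq1$.
\item A plane cubic, where $p=2$.
\end{enumerate}
\end{corollary}

\subsection{The Proofs of Theorem \ref{main} and Corollary \ref{list}}
Let $X$ be a smooth hypersurface with equation $f$ of degree $d\geq3$. Put $q=d-1$ and $N=n-1$; we do not yet assume that $q$ is a power of $p$. By Theorem \ref{contact}, the degree of $\pi$ is $p^m$ for some $m\geq0$. So \eqref{polar} becomes
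\begin{equation}\label{class}
p^m\deg X^*=d\,q^N.
\end{equation}

We need one lemma on tangent hyperplane sections. It is in the spirit of the bounds of du Plessis and Wall \cite{dPW99}, which relate large Tjurina numbers to relations of low degree among partial derivatives.

\begin{lemma}\label{section}
Assume $p\nmid d$, and let $H\in X^*$. The scheme-theoretic fiber $\pi^{-1}(H)$ is the subscheme of $H$ defined by the partial derivatives of $f|_H$. If it has length $q^N$, then $\nabla f$ maps $H$ into a hyperplane.
\end{lemma}

\begin{proof}
Choose coordinates so that $H$ is defined by $x_n$, and write $\partial_i$ for $\partial/\partial x_i$. The fiber is defined by $f,\partial_0f,\dots,\partial_{n-1}f$, and $\partial_nf$ vanishes nowhere on it. Euler's formula $d\cdot f=\sum x_i\partial_if$ shows that $x_n,\partial_0f,\dots,\partial_{n-1}f$ define the same subscheme. This proves the first statement.

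The fiber is therefore a finite subscheme of $H\cong\PP^N$ cut out by $N+1$ forms of degree $q$. It lies in the complete intersection of $N$ general linear combinations of these forms, which has length $q^N$. If the lengths agree, then the two schemes are equal. The ideal of the complete intersection is saturated, so all $N+1$ forms then lie in the span of the $N$ combinations. Hence a nontrivial linear combination of $\partial_0f,\dots,\partial_{n-1}f$ vanishes on $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the inequality. Suppose that $p\mid d$. Then $p\nmid q$, so $p^m$ divides $d$, and $\deg X^*=(d/p^m)q^N$.
\begin{itemize}
\item If $N\geq2$, this is at least $q^2>d$.
\item If $N=1$, then $X^*$ has the same geometric genus as $X$, because $\pi$ is purely inseparable. So $\deg X^*\geq d$. As $\deg X^*$ is a multiple of $q=d-1\geq2$, it exceeds $d$.
\end{itemize}
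Now suppose that $p\nmid d$. Then $p^m$ divides $q^N$, so $\deg X^*$ is a multiple of $d$. Thus $\deg X^*\geq d$ in all cases. Moreover, equality holds only if
\begin{equation}\label{equality}
q \text{ is a power of } p\qquad\text{and}\qquad\deg\pi=q^N.
\end{equation}

$(3)\Rightarrow(1)$. For Frobenius forms, this is Proposition \ref{dualmatrix}. For a plane cubic in characteristic two, the restriction of $f$ to a tangent line has the form $s^2(as+bt)$, with partial derivatives $as^2$ and $bs^2$. So $\deg\pi=2$ by Lemma \ref{section}. Then $X^*$ is a plane cubic of geometric genus one, and hence is smooth.

$(1)\Rightarrow(2)$. The map $X\to X^*$ is a finite, surjective and purely inseparable map of smooth varieties, so it is a universal homeomorphism. Thus $X$ and $X^*$ have the same $\ell$-adic Betti numbers. The primitive middle Betti number of a smooth hypersurface of dimension $N$ and degree $r+1$ is
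$$
r^{N+1}-r^N+\dots+(-1)^Nr.
$$
Grouping the terms in consecutive pairs shows that this is nondecreasing on integers $r\geq0$, and strictly increasing for $r\geq1$. Since $q\geq2$, we get $\deg X^*=q+1$.

$(2)\Rightarrow(3)$. By \eqref{equality}, $q$ is a power of $p$, so $d\equiv1$ modulo $p$. Euler's formula becomes $f=\sum x_i\partial_if$, and the partial derivatives have no common zero in $\PP^n$. Apart from the exceptional cubics, it suffices to show that each $\partial_if$ is the $q$-th power of a linear form $L_i$, for then $f=\sum x_iL_i^q$ is a Frobenius form.

Assume first that $n\geq3$. By \eqref{equality} and generic flatness, the fiber of $\pi$ over a general $H\in X^*$ has length $q^N$. By Lemma \ref{section}, the morphism $\nabla f$ maps $H$ into a hyperplane. Since $\deg X^*=d\geq2$, Proposition \ref{recognize} applies with $Y=X^*$ and gives the desired conclusion.

Finally, assume that $n=2$. If $q=2$, we are in the exceptional case of (3), so let $d\geq4$. The extension $k(X)/k(X^*)$ is purely inseparable of degree $q$, so $k(X^*)=k(X)^q$. Hence $\pi$ is the composite of a morphism $\psi\colon X\to\PP^2$ with the map raising coordinates to the $q$-th power. The line bundle $\psi^*\OO(1)$ has degree $d$.

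The three sections defining $\psi$ are linearly independent. Otherwise a linear combination of the $\partial_if$ would vanish on $X$, hence identically, and the $\partial_if$ would have a common zero. By Theorem \ref{noether}, $\psi$ is therefore given by linear forms $L_0,L_1,L_2$. The triples $(\partial_if)$ and $(L_i^q)$ of sections of $\OO_X(q)$ have no base points and define the same map. So they agree on $X$ after rescaling. Since $q<d$, they agree as polynomials.
\end{proof}

\begin{proof}[Proof of Corollary \ref{list}]
Hypersurfaces of degree at least three are covered by Theorem \ref{main} and the normal form recalled in Section \ref{linalg}. For a smooth quadric, the gradient is a linear map. If this map is invertible, the dual is a smooth quadric. If not, the dual is a hyperplane.

Suppose that $c\geq2$ and that $X^*$ is smooth. By Theorem \ref{contact}, $C\to X^*$ is a universal homeomorphism, so the $\PP^{c-1}$-bundle $C$ has the Betti numbers of a smooth hypersurface in $\PP^n$. If $n\geq4$, this is impossible, because $b_2(C)\geq2$ and $b_2(X^*)=1$. If $n=3$, then $X$ is a curve of positive genus, so $b_1(C)>0$ while $b_1(X^*)=0$.
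\end{proof}

In \cite[\S5]{KKP21}, the non-Frobenius split smooth cubic surface of characteristic two is characterized by the absence of triangles. Duality gives a characterization that holds in higher dimensions as well.

\begin{corollary}
Let $X$ be a smooth cubic hypersurface of dimension at least two, in characteristic two. Then $X$ fails to be Frobenius split if and only if $X^*$ is smooth, and this happens if and only if $X^*$ is a cubic.
\end{corollary}

\begin{proof}
By Fedder's criterion (see \cite[\S2]{KKP21}), $X$ fails to be Frobenius split exactly when its equation lies in $\langle x_0^2,\dots,x_n^2\rangle$, that is, when the equation is a Frobenius form. Now apply Theorem \ref{main}.
\end{proof}

We end with an example showing that smoothness of $X^*$ cannot be replaced by injectivity of the Gauss map.

\begin{example}\label{injective}
Let $g(x_1,\dots,x_r)$ be a form of degree $p+1$ that is not a Frobenius form. For instance, take $x_1^2x_2^{p-1}$ if $p$ is odd, or $x_1x_2x_3$ if $p=2$. Let $X\subset\PP^{2r-1}$ be defined by
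$$
f=\sum_{i=1}^r(x_i^pz_i+x_iz_i^p)+g(x_1,\dots,x_r).
$$
The partial derivatives of $f$ are $x_i^p$ and $z_i^p+\partial g/\partial x_i$. They vanish simultaneously only at the origin, and their values determine first the $x_i$ and then the $z_i$. So $X$ is smooth and its Gauss map is injective. But $f$ is not a Frobenius form, so $X^*$ is singular.

By \eqref{class} and Theorem \ref{main}, $\deg X^*\geq pd$. On the other hand, the $p^2$-th power of each variable is a polynomial in the partial derivatives. Hence $f^{p^2}$ is a form of degree $pd$ in them, and this form vanishes on $X^*$. So $\deg X^*=pd$, which is the smallest value above $d$ that \eqref{class} permits.
\end{example}

{\small
\begin{thebibliography}{KKP22}

\bibitem[Bea90]{Bea90}
A.~Beauville, \emph{Sur les hypersurfaces dont les sections hyperplanes sont \`a module constant}, The Grothendieck Festschrift, Vol.~I, Progr. Math., vol.~86, Birkh\"auser, 1990, pp.~121--133.

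\bibitem[Che22]{Che22}
R.~Cheng, \emph{Geometry of $q$-bic hypersurfaces}, Ph.D. thesis, Columbia University, 2022, arXiv:2205.05273.

\bibitem[dPW99]{dPW99}
A.~A. du Plessis and C.~T.~C. Wall, \emph{Application of the theory of the discriminant to highly singular plane curves}, Math. Proc. Cambridge Philos. Soc. \textbf{126} (1999), 259--266.

\bibitem[Ful98]{Ful98}
W.~Fulton, \emph{Intersection theory}, second ed., Springer-Verlag, 1998.

\bibitem[Har86]{Har86}
R.~Hartshorne, \emph{Generalized divisors on Gorenstein curves and a theorem of Noether}, J. Math. Kyoto Univ. \textbf{26} (1986), 375--386.

\bibitem[Hef89]{Hef89}
A.~Hefez, \emph{Nonreflexive curves}, Compositio Math. \textbf{69} (1989), 3--35.

\bibitem[HH92]{HH92}
M.~Hochster and C.~Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. (2) \textbf{135} (1992), 53--89.

\bibitem[Hom87]{Hom87}
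M.~Homma, \emph{Funny plane curves in characteristic $p>0$}, Comm. Algebra \textbf{15} (1987), 1469--1501.

\bibitem[Kaj89]{Kaj89}
H.~Kaji, \emph{On the Gauss maps of space curves in characteristic $p$}, Compositio Math. \textbf{70} (1989), 177--197.

\bibitem[KKP21]{KKP21}
Z.~Kadyrsizova, J.~Kenkel, J.~Page, J.~Singh, K.~E. Smith, A.~Vraciu, and E.~E. Witt, \emph{Cubic surfaces of characteristic two}, Trans. Amer. Math. Soc. \textbf{374} (2021), 6251--6267.

\bibitem[KKP22]{KKP22}
Z.~Kadyrsizova, J.~Kenkel, J.~Page, J.~Singh, K.~E. Smith, A.~Vraciu, and E.~E. Witt, \emph{Lower bounds on the $F$-pure threshold and extremal singularities}, Trans. Amer. Math. Soc. Ser. B \textbf{9} (2022), 977--1005.

\bibitem[KP91]{KP91}
S.~Kleiman and R.~Piene, \emph{On the inseparability of the Gauss map}, Enumerative algebraic geometry (Copenhagen, 1989), Contemp. Math., vol.~123, Amer. Math. Soc., 1991, pp.~107--129.

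\bibitem[Nom95]{Nom95}
A.~Noma, \emph{Hypersurfaces with smooth dual varieties}, Amer. J. Math. \textbf{117} (1995), 1507--1515.

\bibitem[Nom97]{Nom97}
A.~Noma, \emph{Stability of Frobenius pull-backs of tangent bundles and generic injectivity of Gauss maps in positive characteristic}, Compositio Math. \textbf{106} (1997), 61--70.

\bibitem[Wal56]{Wal56}
A.~H. Wallace, \emph{Tangency and duality over arbitrary fields}, Proc. London Math. Soc. (3) \textbf{6} (1956), 321--342.

\end{thebibliography}
}

\end{document}
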